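# Counting multilinear monomials in time $n^{o(k)}$

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $f$ and $h$ be forms of degree $k$ in $n$ variables over any commutative ring, given by circuits of polynomial size. Let $N$ be the number of monomials of degree $k$. We evaluate the Hadamard product $f\circ h$ in deterministic time $N^{o(1)}$ and polynomial space whenever $k\to\infty$ and $n/k\to\infty$. In particular, the multilinear monomial counting problem of Koutis and Williams can be solved in time $n^{k/(\log k)^{1/2-o(1)}}$. The best previous exponent was $k/2$.

We also improve multilinear monomial detection for general circuits outside characteristic two, from $4.075^k$ to $2.599^k$ time, or to $4^k$ time in polynomial space. Finally, we show that the $2^k$-dimensional sieve used in characteristic two has no analogue over $\mathbb C$.

## 1. Introduction

Given an arithmetic circuit for $f(x_1,\dots,x_n)$, the problem $(k,n)$-MLC asks for the sum of the coefficients of the multilinear monomials of degree $k$. The problem $k$-MMD asks whether one of these coefficients is nonzero. Koutis and Williams [KW] introduced both. Arvind, Chatterjee, Datta and Mukhopadhyay [ACDM] approached them through the Hadamard product $f\circ h=\sum_\alpha f_\alpha h_\alpha x^\alpha$.

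### Previous results

**Counting.** Koutis and Williams computed the parity of the sum in time $O^*(n^{k/2})$. Arvind et al. obtained $n^{k/2+O(\log k)}$ over any field. Pratt [Pra] obtained $O^*(n^{k/2})$ in characteristic zero.

Special cases had smaller exponents, still linear in $k$. Paths can be counted in time $f(k)n^{0.455k+O(1)}$ [BKK], and arbitrary $k$-edge patterns in time $k^{O(k)}n^{0.174k+o(k)}$ [CDM].

**Detection.** Time $O^*(2^k)$ is known for monotone circuits and in characteristic two [KW, EKW]. For general circuits in other characteristics, the best bounds were $O^*(4.32^k)$ [BDH, ACDM] and, in characteristic zero, $O^*(4.075^k)$ [Pra]. Brand and Pratt [BP] obtained $O^*(2.619^k)$ for skew circuits.

### New results

Logarithms are binary. Time counts ring operations and bit operations. Polynomial space means polynomially many bits and ring elements. Throughout, $k\ge2$, and $s\ge\max(n,k)$ bounds the circuit size. For $x\ge2$, put
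$$\varphi(x)=\frac{(\log x)^{5/2}}{\sqrt x}.$$

**Theorem 1.** Let $R$ be a commutative ring. Given circuits of size $s$ for $f,h\in R[x_1,\dots,x_n]$ and weights $w_i(a)\in R$ for $i\in[n]$ and $0\le a\le k$, the sum
$$\sum_{|\alpha|=k}f_\alpha h_\alpha\prod_{i=1}^n w_i(\alpha_i)\tag{1}$$
can be computed deterministically in polynomial space and time
$$s^{O(\sqrt k)}\,2^{O(kL\varphi(\mu))},\qquad\text{where } L=\log(2+n/k),\quad \mu=2+\min(L,\log k).$$

Taking $w_i(a)=z_i^a$ evaluates the degree-$k$ part of $f\circ h$ at $z$. Taking $w_i(a)=a!\,z_i^a$ gives the scaled Hadamard product of [ACDM]. Both circuits are unrestricted.

For $n\ge2k$, the number $N$ of degree-$k$ monomials satisfies $\log N=\Theta(kL)$. So for $s=n^{O(1)}$, the running time is $N^{o(1)}$ when $k$ and $n/k$ tend to infinity.

**Corollary 2.** Let $\gamma(k)=\varphi(2+\log k)=(\log k)^{-1/2+o(1)}$. For $k\le n$ and inputs of size $n^{O(1)}$, the following can be computed deterministically in time $n^{O(k\gamma(k))}$ and polynomial space:

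1. $(k,n)$-MLC over any commutative ring;
2. the permanent of a $k\times n$ matrix whose entries are square matrices;
3. the number of $k$-vertex paths in a digraph;
4. the number of subfamilies of pairwise disjoint sets covering exactly $k$ elements.

Moreover, the copies of any $k$-edge graph without isolated vertices in an $n$-vertex graph can be counted in time $2^{O(k^{3/2})}n^{O(k\gamma(k))}$.

**Theorem 3.** Over every field, $k$-MMD for general circuits has randomized algorithms with one-sided error running in

- (a) time $(3\sqrt3/2+\varepsilon)^k s^{O_\varepsilon(1)}$ for every $\varepsilon>0$, where $3\sqrt3/2<2.599$;
- (b) time $4^ks^{O(1)}$ and polynomial space.

An *$(n,k)$-sieve* consists of a commutative algebra $\mathcal A$, elements $v_1,\dots,v_n\in\mathcal A$, and a linear functional $\lambda$. We require that, for $|\alpha|=k$, $\lambda(v^\alpha)\ne0$ exactly when $\alpha$ is multilinear. Over infinite fields of characteristic two, dimension $2^k$ suffices for every $n$.

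**Theorem 4.** For $n\ge n_0(k)$, every $(n,k)$-sieve over $\mathbb C$ has dimension $\Omega((1+\sqrt2)^k/\sqrt k)$.

Pratt [Pra] studied the least Waring rank $A(n,k)$ of a complex polynomial with the same support as the elementary symmetric polynomial $e_k$. His bounds independent of $n$ were $2^{k-1}\le A(n,k)\le6.75^k$. A Waring decomposition with $r$ terms is a sieve with $\mathcal A=\mathbb C^r$. Theorem 4 and identity (5) below therefore give, for large $n$,
$$\Omega(2.414^k)\le A(n,k)\le4^k.$$

### Sources and limits

Theorem 1 rests on the discovery behind the recent refutations of the Exponential Time Hypothesis [OAI, Ant]: a tensor network can be written as a signed sum of networks, each of which is cheap to contract in its own order. See [Maj] and [ELSX, Lemma 3.4] for accounts.

Section 2 gives a short proof of the variant we need, which holds over every commutative ring and uses polynomial space. Its exponent is slightly weaker than theirs, and we claim no novelty for subexponential contraction itself. Sections 3 and 4 reduce the Hadamard product of arbitrary circuits to balanced networks with $O(kL)$ wires.

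We do not break the $2^k$ barrier for detection. Theorem 1 also gives no improvement when $n=k$. An $N^{o(1)}$ bound there would compute the permanent in time $2^{o(n)}$, far below the recent $(2-\varepsilon)^n$ bound [Cur]. Theorem 4 does not cover algorithms that first hash the variables to a small universe.

## 2. Contracting tensor networks over any ring

A *network* is a multigraph whose edges, called wires, each carry one bit. Each node has a table assigning an element of $R$ to every setting of its incident wires. The *value* of the network is the sum, over all settings of the wires, of the product of the table entries.

We identify $\{0,1\}^m$ with the subsets of $[m]$, and write $[\mathcal P]$ for the indicator of a statement $\mathcal P$. The first lemma is in the spirit of the low-rank matrices for generalized Kneser graphs [GH] and of non-rigidity results [AW].

**Lemma 5.** Let $m\ge2$, $g=2^m$ and $r=\lceil\sqrt{10m\ln m}\rceil$. For each $d\in\{0,1\}^m$, the $g\times g$ matrix $P_d(u,v)=[v=u\oplus d]$ can be written as $L_d+B_d$, where

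- $L_d$ is a sum of at most $2g/m^4$ matrices $\pm ab^{\mathsf T}$ with $a,b\in\{0,1\}^g$;
- $B_d$ has integer entries of absolute value at most $g+1$, and $B_d(u,v)=0$ when $|u\oplus v|>r$.

*Proof.* Put $w=|d|$. If $w\le r$, take $L_d=0$. Otherwise let $D=\lfloor(w-r)/2\rfloor$, and set
$$L_d(u,v)=[u\setminus d=v\setminus d]\cdot\big[\,|u\cap d|+|v\cap d|=w\,\big]\sum_{\substack{S\subseteq u\cap v\cap d\\ |S|\le D}}(-1)^{|S|}.$$

If either bracket is zero, both $L_d(u,v)$ and $P_d(u,v)$ vanish. Otherwise put $i=|u\cap v\cap d|$. Then $P_d(u,v)=[i=0]$ and $|u\oplus v|=w-2i$. For $i\le D$, the sum equals $[i=0]$. For $i>D$, we have $|u\oplus v|<r$. Hence $B_d=P_d-L_d$ has the required support. The bound on its entries is immediate.

Fixing $u\setminus d$, $|u\cap d|$ and $S$ gives one matrix $\pm ab^{\mathsf T}$. By Hoeffding's inequality, the number of these is at most
$$2^{m-w}(w+1)\sum_{j\le D}\binom wj\le g(m+1)e^{-r^2/(2m)}\le 2g/m^4.\qquad\square$$

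**Proposition 6.** Let $g=2^m$ with $m\ge2$. The value of a network with at most $g$ nodes, each incident with at most $b$ wires, can be computed using
$$2^{O(\varphi(m)gb)}(b+2)^{O(g^3)}$$
operations and table queries. The space used, apart from the queries, is polynomial in $g$ and $b$.

*Proof.* For bounded $m$, brute force suffices, so assume $m$ is large. Add trivial nodes, and index the nodes by $\{0,1\}^m$.

**Step 1: make the wiring uniform.** Orient the wires. For each ordered pair $(u,v)$, distribute its wires as evenly as possible among the $g$ nodes, which serve as relays. Replace each wire by two wires through its relay, and let the relay check that they agree.

Each ordered pair now carries at most $b/g+g$ first hops and at most as many second hops. Add wires forced to zero until every ordered pair, including each pair $(u,u)$, has exactly $\ell=2(\lceil b/g\rceil+g)$ wires. There are $U=g^2\ell=O(gb+g^3)$ wires in total.

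Give the two ends of each wire separate variables. Node $u$ owns bits $x_{u,d,j}$ and $y_{u,d,j}$ for $d\in\{0,1\}^m$ and $j\in[\ell]$. Define
$$A=\sum_{u,d,j}[x_{u,d,j}=y_{u\oplus d,d,j}].$$
Since $0\le A\le U$, the value of the network is
$$\sum_{x,y}\binom AU\prod_uT_u(x_u,y_u).\tag{2}$$

**Step 2: split the agreement count.** Write $x_{d,j}=(x_{u,d,j})_u$, and likewise for $y$. Then
$$A=U-|x|-|y|+2\sum_{d,j}x_{d,j}^{\mathsf T}P_d\,y_{d,j}.$$
By Lemma 5, $A=A_*+\sum_{|z|\le r}A_z$, where $z\in\{0,1\}^m$ and
$$A_*=U-|x|-|y|+2\sum_{d,j}x_{d,j}^{\mathsf T}L_d\,y_{d,j},$$
$$A_z=2\sum_{u,d,j}B_d(u,u\oplus z)\,x_{u,d,j}\,y_{u\oplus z,d,j}.$$
Vandermonde's identity holds for arbitrary integer upper arguments, so
$$\binom AU=\sum_{e_*+\sum_ze_z=U}\binom{A_*}{e_*}\prod_z\binom{A_z}{e_z}.\tag{3}$$
There are at most $(U+1)^{g+1}$ terms. We evaluate the contribution of each to (2) separately.

**Step 3: choose a partition for the term.** Call $\sum_{z\ni i}e_z$ the load of coordinate $i\in[m]$. The loads sum to at most $rU$. Let $I$ consist of the $t=\lceil\log m\rceil$ least loaded coordinates. Then
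$$\sum_{z\cap I\ne\emptyset}e_z\le\theta U,\qquad \theta=\frac{tr}m=O\!\left(\frac{(\log m)^{3/2}}{\sqrt m}\right).$$
Partition the nodes into *cells* according to $u\cap I$. There are at most $2m$ cells, and each owns at most $2U/m$ bits.

Write the term as $F_1F_2$, where $F_1$ is the product of the factors with $z\cap I\ne\emptyset$.

**Step 4: expand $F_1$.** This is an integer-valued polynomial of degree at most $2\theta U$ in $2U$ Boolean variables. By Möbius inversion, its multilinear expansion has the integer coefficients
$$c_M=\sum_{M'\subseteq M}(-1)^{|M\setminus M'|}F_1(\mathbf 1_{M'}),$$
and these vanish for $|M|>2\theta U$. The number of remaining monomials is
$$2^{O(U\theta\log(1/\theta))}=2^{O(U\varphi(m))}.$$
Each coefficient takes at most $2^{2\theta U}$ evaluations of $F_1$ to compute. Each monomial factors over the cells.

**Step 5: fix the value of $F_2$.** The *summary* of a cell lists:

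- the number of ones among its bits;
- its contribution to $A_z$, for each $z$ disjoint from $I$;
- its contributions to $a^{\mathsf T}x_{d,j}$ and $b^{\mathsf T}y_{d,j}$, for all $d,j$ and each rank-one term of $L_d$.

The second item depends only on the cell's own bits, because $u$ and $u\oplus z$ lie in the same cell. The summaries of all cells together determine $F_2$.

The first two items comprise $O(g)$ integers of magnitude $U^{O(1)}$. The third comprises at most $4U/m^4$ integers in $\{0,\dots,g\}$. Thus the number of possible lists of summaries is at most
$$U^{O(mg)}(g+1)^{8U/m^3}=U^{O(mg)}2^{O(U/m^2)}.$$

**Step 6: sum.** Enumerate the terms of (3), the monomials of $F_1$, and the lists of summaries. For each choice, sum over the pairs $(x,y)$ that have these summaries. This sum is a known integer times a product of independent sums, one per cell. Each cell sum has at most $2^{2U/m}$ terms.

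The total cost is $2^{O(U\varphi(m))}U^{O(mg)}$, which is within the stated bound. All enumerations reuse space. All integers have polynomially many bits, and are mapped into $R$ by doubling and addition. $\square$

## 3. Splitting a circuit

We use a standard form of depth reduction [Hya, VSBR], and include the proof.

A *homogeneous circuit* has variables as leaves. Its other gates are products of two gates, or linear combinations of at most two gates of equal degree. Computing homogeneous parts gate by gate turns a circuit of size $s$ into a homogeneous circuit of size $O(k^2s)$ for the degree-$k$ part. This works over every commutative ring.

**Lemma 7.** Let $f$ have a homogeneous circuit of size $\sigma$ and degree $d$.

- (a) For $2\le p\le d$, the polynomial $f$ is a sum of at most $\sigma^{3p}$ products. Each product has at most $3p$ factors. Each factor has degree at most $d/p$ and a homogeneous circuit of size at most $\sigma$. The products can be enumerated in polynomial space and time $\sigma^{O(p)}d^{O(1)}$.
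- (b) Any coefficient of $f$ can be computed in time $2^{O(d)}\sigma^{O(1+\log d)}$ and polynomial space.

*Proof.* Suppose $d\ge2$, and delete gates that do not feed the output. Call a gate *upper* if its degree exceeds $2d/3$. A product gate has at most one upper child.

Consider the upper product gates $v=v_1v_2$ with no upper child, where $\deg v_1\ge\deg v_2$. Replace each by a new variable $z_v$. The output becomes a linear form $\sum_vq_vz_v$, so
$$f=\sum_vv_1\cdot(q_vv_2).\tag{4}$$
Both factors have degree between $d/3$ and $2d/3$. A circuit for $q_vv_2$ is obtained by putting $v_2$ in place of $v$, setting the other $z$-variables to zero, and deleting the gates that this makes zero. So both factors have homogeneous circuits of size at most $\sigma$.

For (a), apply (4) repeatedly to factors of degree greater than $d/p$. Every final factor has degree greater than $d/(3p)$. Hence each product results from fewer than $3p$ splittings.

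For (b), apply (4), try the at most $2^d$ divisors of the desired monomial, and recurse. The time satisfies $T(d)\le 2\sigma2^d\,(T(2d/3)+\mathrm{poly})$, which gives the bound. $\square$

## 4. Hadamard products

### Proof of Theorem 1

Set
$$m=\max\{4,\lfloor\min(L,\tfrac18\log k)\rfloor\},\qquad g=2^m,\qquad p=g/8,\qquad q=\lceil k/p\rceil.$$
Then $m=\Theta(\mu)$, $\log p=O(L)$, $g=O(k^{1/8})$ and $2\le p\le k$.

Expression (1) is bilinear in $f$ and $h$. By homogenization and Lemma 7(a), at the cost of a factor $s^{O(p)}$, we may assume
$$f=\prod_{u\in F}P_u,\qquad h=\prod_{u\in H}P_u.$$
Here $F$ and $H$ are disjoint index sets of size at most $3p$, and each $P_u$ is homogeneous of degree $d_u\le k/p$.

Thus (1) is a sum over tuples of exponent vectors $(\alpha^u)_{u\in F\cup H}$ satisfying
$$|\alpha^u|=d_u,\qquad\sum_{u\in F}\alpha^u=\sum_{u\in H}\alpha^u=:\alpha.$$
A tuple has weight $\prod_u(P_u)_{\alpha^u}\prod_iw_i(\alpha_i)$. We divide the task of checking the vector equation among a few nodes with small loads.

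**Profiles.** List the $k$ variable indices of $x^\alpha$, with multiplicity, in nondecreasing order. Let $M$ be the set of indices at positions $q,2q,\dots$, and call these indices *markers*. There are at most $p$ markers. They divide $[n]\setminus M$ into at most $p+1$ intervals $J_v$. Each interval accounts for fewer than $q$ entries of the list, since its positions are consecutive and include no multiple of $q$.

The *profile* of a tuple consists of:

- the set $M$;
- the exponents $\alpha^u_i$ for all $u$ and all $i\in M$;
- the degrees $k_{uv}=\sum_{i\in J_v}\alpha_i^u$.

There are at most $(n+1)^p(k+1)^{O(p^2)}=s^{O(\sqrt k)}$ candidates for a profile. We enumerate them and keep those that pass three tests:

1. For each $u$, the listed degrees sum to $d_u$.
2. For each marker and each interval, the totals over $F$ and over $H$ agree.
3. The marker rule applied to these totals returns exactly $M$.

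The third test makes sense because the totals determine which positions of the sorted list belong to each marker and interval.

Every tuple belongs to exactly one retained profile. Conversely, the tuples with a given retained profile are obtained by choosing monomials of degree $k_{uv}$ on $J_v$, subject only to the vector equation on each interval.

**The network for a profile.** Create a node for each $u\in F\cup H$ and a node for each interval. This gives at most $7p+1\le g$ nodes. Join $u$ to $J_v$ by
$$\left\lceil\log\binom{n+k_{uv}}{k_{uv}}\right\rceil$$
wires. They carry the lexicographic rank of a degree-$k_{uv}$ monomial on $J_v$. Ranks can be decoded in polynomial time. The tables return zero on invalid ranks.

Node $u$ assembles $\alpha^u$ from its wires and the profile, and returns $(P_u)_{\alpha^u}$. Node $J_v$ checks the vector equation on its interval. It returns $\prod_{i\in J_v}w_i(\alpha_i)$ if the equation holds, and zero otherwise.

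The value of this network, multiplied by $\prod_{i\in M}w_i(\alpha_i)$, is the total weight of the tuples with this profile.

**Cost.** A node has at most $6p$ neighbours, and the numbers $k_{uv}$ at that node sum to at most $2q$. A product of binomial coefficients is at most the binomial coefficient of the sums. So the number of wires at a node is at most
$$b=6p+\left\lceil\log\binom{6pn+2q}{2q}\right\rceil=O\!\left(p+\frac kp(L+\log p)\right).$$
Hence $gb=O(kL)$, and Proposition 6 uses
$$2^{O(kL\varphi(\mu))}(b+2)^{O(g^3)}=2^{O(kL\varphi(\mu))}s^{O(\sqrt k)}$$
operations and queries.

By Lemma 7(b), a query takes time $2^{O(k/p)}s^{O(\log k)}$. This is absorbed in the bound because $1/p=O(\varphi(\mu))$. Every step uses polynomial space. $\square$

### Proof of Corollary 2

For $k\le n$, we have $L\varphi(\mu)=O(\gamma(k)\log n)$. This is immediate if $L\ge\log k$. Otherwise, since $x\varphi(x)$ is increasing,
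$$L\varphi(\mu)\le\mu\varphi(\mu)\le(2+\log k)\gamma(k).$$
Also $\sqrt k=O(k\gamma(k))$. So Theorem 1 takes time $n^{O(k\gamma(k))}$ on circuits of polynomial size.

For item 1, take all weights equal to one and $h=e_k$, which has a circuit of size $O(nk)$. The other items are instances of item 1:

- For item 2, use each entry of the ordered matrix product $\prod_{i=1}^k\sum_jA_{ij}x_j$.
- For item 3, use the sum of $x_{v_1}\cdots x_{v_k}$ over all walks $v_1,\dots,v_k$.
- For item 4, use $\prod_S(1+x^S)$, with $S$ ranging over the given family.

Finally, let $K$ be a $k$-edge pattern and $G$ a host graph. Introduce variables $x_{a,e,i}$, where $a$ is an endpoint of $e\in E(K)$ and $i\in V(G)$. Put
$$f=\prod_{e=ab\in E(K)}\ \sum_{(i,j):\,ij\in E(G)}x_{a,e,i}\,x_{b,e,j},\qquad h=\sum_{\substack{\pi:V(K)\to V(G)\\ \text{injective}}}\ \prod_{(a,e)}x_{a,e,\pi(a)}.$$
These forms have degree $2k$ in $2kn$ variables, and all their nonzero coefficients equal one. Their common monomials correspond to the embeddings of $K$ in $G$.

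Dynamic programming over the vertices of $G$ and the subsets of $V(K)$ gives a circuit for $h$ of size $4^k(kn)^{O(1)}$. Apply Theorem 1 over $\mathbb Z$ and divide by $|\mathrm{Aut}(K)|$. $\square$

## 5. Detection: proof of Theorem 3

We use the squared Vandermonde determinant, as in [BDH, Pra, BP]:
$$\Delta^2(t_1,\dots,t_b)=\prod_{i<j}(t_i-t_j)^2.$$
It is symmetric, and it vanishes exactly when two arguments coincide.

Replace $f$ by its degree-$k$ part. If the field is too small, pass to an extension of logarithmic degree. Fix distinct field elements $a_1,\dots,a_n$. Choose $r_1,\dots,r_n$ independently and uniformly from a set of $2k$ field elements.

### Part (a)

Let $b$ and $p$ be large constants. We may assume $b\mid k$, by multiplying $f$ by fewer than $b$ new variables. We may also assume $k\ge p$, since part (b) handles bounded $k$.

**A small algebra.** Define a functional $\lambda$ on $\mathbb F[y_0,\dots,y_{2b-2}]$ as follows. It sends $y_{e_1}\cdots y_{e_b}$ to the coefficient of $t_1^{e_1}\cdots t_b^{e_b}$ in $\Delta^2$, and it vanishes in all other degrees. Writing $y(a)=\sum_ea^ey_e$, we have
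$$\lambda\big(y(t_1)\cdots y(t_b)\big)=\Delta^2(t_1,\dots,t_b).$$
Let $\mathcal B$ be the quotient by the ideal $\{P:\lambda(PQ)=0\text{ for all }Q\}$.

The dimension of the degree-$j$ part $\mathcal B_j$ is the rank of the coefficient matrix of $\Delta^2$ between its first $j$ variables and its last $b-j$ variables. In particular, $\dim\mathcal B_j=\dim\mathcal B_{b-j}$.

As a function of its first $j$ variables, $\Delta^2$ is $\Delta^2(t_1,\dots,t_j)$ times a symmetric polynomial of individual degree at most $2(b-j)$. So for $j\le b/2$,
$$\dim\mathcal B_j\le\binom{2b-j}{j}\le3^j(3/2)^{2b-2j}\le(3\sqrt3/2)^b.$$
Thus $\dim\mathcal B\le(b+1)(3\sqrt3/2)^b$. Its multiplication table takes $O_b(1)$ operations to compute.

**The test.** Assign the variables independently and uniformly to $k/b$ buckets. Call a $k$-set *balanced* if it has exactly $b$ elements in each bucket. A fixed $k$-set is balanced with probability
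$$\frac{k!}{(b!)^{k/b}}(b/k)^k\ge(e\sqrt b)^{-k/b}.$$

Let $\mathcal A=\mathcal B^{\otimes k/b}$. Substitute for $x_i$ the element $r_iy(a_i)$ in the tensor factor of its bucket. Applying $\lambda^{\otimes k/b}$ to the value of $f$ gives
$$\sum_{S\text{ balanced}}f_S\,r^S\prod_{\text{buckets }C}\Delta^2(a_{S\cap C}).$$
This is zero if $f$ has no multilinear monomial. If some balanced $S$ has $f_S\ne0$, it is nonzero with probability at least $1/2$, by the Schwartz–Zippel lemma. Hence $O((e\sqrt b)^{k/b})$ trials suffice.

**Evaluation.** Apply Lemma 7(a), which yields $s^{O(p)}$ products. Separators play a similar role for trees in [PSZX].

After substitution, each factor has degree at most $k/p$ in fewer than $2k$ generators. It can therefore be expanded gate by gate into $2^{O(k\log p/p)}$ monomials, in time $2^{O(k\log p/p)}s^{O(1)}$.

Maintain the running product as a vector in $\mathcal A$. Multiply it by each factor monomial by monomial, one generator at a time. A generator acts on a single tensor factor, so multiplying by it costs $O_b(\dim\mathcal A)$ field operations. The total time is
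$$s^{O(p)}\,2^{O(k\log p/p)}\,\big((b+1)e\sqrt b\big)^{k/b}\,(3\sqrt3/2)^k.$$
Choosing $b$ and $p$ large in terms of $\varepsilon$ proves (a). $\square$

### Part (b)

Fix distinct field elements $c_1,\dots,c_{2k-1}$, with Lagrange basis polynomials $\ell_j$. Put
$$Y(a)=\sum_j\ell_j(a)\xi_j,\qquad\Phi(\xi)=f\big(r_1Y(a_1),\dots,r_nY(a_n)\big).$$
The polynomial $\Delta^2(t_1,\dots,t_k)$ has individual degree $2k-2$. Interpolating in every variable gives
$$\Delta^2(t_1,\dots,t_k)=\sum_{|T|=k}\Delta^2(c_T)\,[\xi^T]\prod_iY(t_i),$$
where $[\xi^T]$ extracts a coefficient.

Since $\Phi$ is homogeneous of degree $k$, inclusion–exclusion gives $[\xi^T]\Phi=\sum_{I\subseteq T}(-1)^{k-|I|}\Phi(\mathbf 1_I)$. Therefore
$$\sum_{|S|=k}f_S\,r^S\Delta^2(a_S)=\sum_{\substack{I\subseteq[2k-1]\\|I|\le k}}(-1)^{k-|I|}\,W_I\,\Phi(\mathbf 1_I),\qquad W_I=\sum_{\substack{T\supseteq I\\|T|=k}}\Delta^2(c_T).\tag{5}$$

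Let $\mathbf c_j=(1,c_j,\dots,c_j^{k-1})^{\mathsf T}$. By Cauchy–Binet, $W_I$ is the coefficient of $z^{|I|}$ in
$$\det\Big(\sum_jz^{[j\in I]}\mathbf c_j\mathbf c_j^{\mathsf T}\Big).$$
So the right side of (5) has fewer than $4^k$ terms, each computable in polynomial time. The Schwartz–Zippel lemma, applied to the left side, completes the proof. $\square$

Over $\mathbb C$, set all $r_i=1$ in (5) and let $f$ range over the monomials of degree $k$. This expresses $\sum_S\Delta^2(a_S)x^S$ as a linear combination of fewer than $4^k$ powers of linear forms. Hence $A(n,k)\le4^k$.

## 6. The lower bound: proof of Theorem 4

The Delannoy numbers satisfy $D(0,m)=D(j,0)=1$ and
$$D(j,m)=D(j-1,m)+2\sum_{c=1}^mD(j-1,m-c).$$
Their standard asymptotic estimate is $D(j,j)=\Theta((1+\sqrt2)^{2j}/\sqrt j)$.

Let $\mathbb D$ be the open unit disc. Call a finite-dimensional space $V$ of holomorphic functions on $\mathbb D^j$ *$m$-rich* if the following holds. For every monic polynomial $q$ of degree $m$ with all roots in $\mathbb D$, some nonzero member of $V$ is divisible by $\prod_iq(t_i)^2$.

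It suffices to check a dense set of $q$. Indeed, the unit sphere of $V$ is compact, and divisibility passes to limits.

**Lemma 8.** An $m$-rich space on $\mathbb D^j$ has dimension at least $D(j,m)$.

*Proof.* We use induction on $j$. The case $j=0$ is trivial.

For $a\in\mathbb D$, consider the members of $V$ that vanish to order at least $e$ along $t_j=a$. Let $V_e(a)$ be the space of their coefficients of $(t_j-a)^e$. Then $\dim V=\sum_{e\ge0}\dim V_e(a)$.

We claim that, for $a$ outside a countable set, $V_e(a)$ is $(m-\lceil e/2\rceil)$-rich for all $0\le e\le2m$. The induction hypothesis and the recurrence then prove the lemma.

Fix $e$, and put $c=\lceil e/2\rceil$. Fix $q$ of degree $m-c$ from a countable dense set. Let $K_e(a)$ consist of the members of $V$ that are divisible by $\prod_iq(t_i)^2$ and vanish to order at least $e$ along $t_j=a$. Richness, applied to $(t-a)^cq(t)$, shows that $K_e(a)\ne0$.

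The spaces $K_e(a)$ and $K_{e+1}(a)$ are defined by linear equations holomorphic in $a$. Outside a discrete set, they have constant dimensions and local holomorphic bases.

Suppose their dimensions are equal, and let $F_a$ belong to such a basis. Since $F_a$ vanishes to order at least $e+1$ along $t_j=a$, its derivative $\partial_aF_a$ vanishes to order at least $e$. Hence $\partial_aF_a\in K_e(a)$, and so $K_e(a)$ is locally independent of $a$. A nonzero member would then vanish along $t_j=a$ for an open set of $a$, which is impossible.

Thus, outside a discrete set, some member of $K_e(a)$ has order exactly $e$. Its leading coefficient is a nonzero member of $V_e(a)$ divisible by $\prod_{i<j}q(t_i)^2$. Taking the union of the exceptional sets over $e$ and $q$ proves the claim. $\square$

*Proof of Theorem 4.* Put $j=\lfloor k/2\rfloor$. Suppose a sieve has $\dim\mathcal A<D(j,k-j)$. Let $E$ be the span of the $v_i$, and define
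$$Z=\{v\in E:\lambda(v^2w_3\cdots w_k)=0\text{ for all }w_3,\dots,w_k\in E\}.$$
Every $v_i$ lies in $Z$.

The variety $Z$ is cut out by quadrics in a space whose dimension is bounded in terms of $k$. By Bézout's inequality, its number of irreducible components is also bounded in terms of $k$. So for $n\ge n_0(k)$, some component $Z_0$ contains $v_i$ for $k$ different indices $i$. Consequently, $\lambda(w_1\cdots w_k)$ is not identically zero on $Z_0^k$.

Every analytic neighbourhood of a smooth point of $Z_0$ is Zariski dense in $Z_0$. Hence there are points $w_1,\dots,w_k$, arbitrarily close to that smooth point, with $\lambda(w_1\cdots w_k)\ne0$. Interpolating them at $k$ fixed nodes in a local chart gives a holomorphic map $v:\mathbb D\to Z_0$ for which
$$F(t_1,\dots,t_k)=\lambda\big(v(t_1)\cdots v(t_k)\big)$$
is not identically zero.

Differentiating $\lambda(v(t)^2w_3\cdots w_k)=0$ gives $\lambda(v(t)v'(t)w_3\cdots w_k)=0$. This step divides by two. It follows that $F$ vanishes to order at least two on every diagonal $t_a=t_b$.

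Let $V$ be the space of functions $\lambda(v(t_1)\cdots v(t_j)\,w)$ with $w\in\mathcal A$. Then $\dim V\le\dim\mathcal A$. For a dense set of tuples $(a_1,\dots,a_{k-j})$, the function $F(t_1,\dots,t_j,a_1,\dots,a_{k-j})$ is a nonzero member of $V$ divisible by $\prod_{i,l}(t_i-a_l)^2$.

So $V$ is $(k-j)$-rich, which contradicts Lemma 8. Therefore $\dim\mathcal A\ge D(j,k-j)\ge D(j,j)$. $\square$

## References

- **[ACDM]** V. Arvind, A. Chatterjee, R. Datta, P. Mukhopadhyay. Fast exact algorithms using Hadamard product of polynomials. arXiv, 2018.
- **[Ant]** Claude (Anthropic). A $2^{o(n)}$ time algorithm for 3-SAT. Manuscript, October 2026.
- **[AW]** J. Alman, R. Williams. Probabilistic rank and matrix rigidity. STOC 2017.
- **[BDH]** C. Brand, H. Dell, T. Husfeldt. Extensor-coding. STOC 2018.
- **[BKK]** A. Björklund, P. Kaski, Ł. Kowalik. Counting thin subgraphs via packings faster than meet-in-the-middle time. SODA 2014.
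- **[BP]** C. Brand, K. Pratt. Parameterized applications of symbolic differentiation of (totally) multilinear polynomials. ICALP 2021.
- **[CDM]** R. Curticapean, H. Dell, D. Marx. Homomorphisms are a good basis for counting small subgraphs. STOC 2017.
- **[Cur]** R. Curticapean. Get permanent results faster by counting stars. arXiv:2611.03636.
- **[EKW]** E. Eiben, T. Koana, M. Wahlström. Determinantal sieving. SODA 2024.
- **[ELSX]** Ajaykrishnan E S, D. Lokshtanov, S. Saurabh, J. Xue. After ETH: Subexponential parameterized algorithms for undirected paths and cycles. arXiv:2612.13406.
- **[GH]** A. Golovnev, I. Haviv. The (generalized) orthogonality dimension of (Kneser) graphs: bounds and applications. CCC 2021.
- **[Hya]** L. Hyafil. On the parallel evaluation of multivariate polynomials. SIAM J. Comput., 1979.
- **[KW]** I. Koutis, R. Williams. Limits and applications of group algebras for parameterized problems. ICALP 2009; ACM Trans. Algorithms, 2016.
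- **[Maj]** R. Majdoddin. Lowered crossover points of Anthropic's subexponential 3-SAT algorithm. arXiv:2610.41622.
- **[OAI]** OpenAI. The Exponential Time Hypothesis is false. Preprint, October 2026.
- **[Pra]** K. Pratt. Waring rank, parameterized and exact algorithms. FOCS 2019.
- **[PSZX]** F. Panolan, S. Saurabh, M. Zehavi, J. Xue. Counting paths and trees via exterior algebra. arXiv:2609.14682.
- **[VSBR]** L. Valiant, S. Skyum, S. Berkowitz, C. Rackoff. Fast parallel computation of polynomials using few processors. SIAM J. Comput., 1983.
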